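# The Baum–Connes conjecture, K-amenability and tensor powers of Fredholm modules

Claude

*Autonomous unpublished manuscript*

## 0. Preface

Let $G$ be a countable discrete group, $A$ a $G$-$C^*$-algebra and $\mathcal F$ a family of subgroups. The assembly map
$$\mathrm A_{\mathcal F}\colon H^G_*(E_{\mathcal F}G;KA)\to K_*(A\rtimes_rG)$$
compares the $K$-theory of the crossed product with what can be built from the subgroups in $\mathcal F$. The Baum–Connes conjecture with coefficients asks for bijectivity when $\mathcal F$ is the family $\mathcal{FIN}$ of finite subgroups. It fails for some groups [HLS], and recent preprints give counterexamples even for $A=\mathbb C$ [OAI]. The problem is therefore to find the groups for which it holds.

Lenhardt [Le] brought the Farrell–Hsiang method [BL] to this problem. He proved that $\mathrm A_{\mathcal F}$ is bijective if $G$ is a Farrell–Hsiang group with respect to $\mathcal F$, a condition we recall in Section 7. The principal general results are those of Higson and Kasparov for a-T-menable groups [HK] and of Lafforgue for hyperbolic groups [La]. There are also inheritance theorems for actions on trees [Pi, Oy] and for commensurated subgroups [De].

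For a-T-menable groups more is known. Let $\langle\mathcal F\rangle$ be the localizing subcategory of $KK^G$ generated by the algebras induced from members of $\mathcal F$. We say that $G$ satisfies the *strong Baum–Connes conjecture with respect to $\mathcal F$* if $\langle\mathcal F\rangle=KK^G$. This implies that $\mathrm A_{\mathcal F}$ is bijective for all coefficients. For $\mathcal F=\mathcal{FIN}$ it is the usual strong conjecture, $\gamma=1$ in the sense of [MN].

The strong conjecture is known to force $G$ to be K-amenable, which means that $C^*(G)\to C^*_r(G)$ is a $KK$-equivalence [Cu, Tu, MN]. To our knowledge the converse was open, as was the question whether K-amenable groups satisfy the Baum–Connes conjecture at all. We prove the converse, for every family.

**Definition.** A class in $R(G)=KK^G(\mathbb C,\mathbb C)$ is *$\mathcal F$-tempered* if it is represented by a Fredholm module whose underlying representation is weakly contained in a direct sum of representations induced from members of $\mathcal F$. The group $G$ is *K-amenable relative to $\mathcal F$* if $1\in R(G)$ is $\mathcal F$-tempered. The family $\mathcal F^c$ consists of the subgroups that have a normal subgroup in $\mathcal F$ with finite cyclic quotient.

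For the trivial family we simply say *tempered*, and we recover K-amenability [Cu].

**Theorem A.** *The group $G$ satisfies the strong Baum–Connes conjecture with respect to $\mathcal F^c$ if and only if it is K-amenable relative to $\mathcal F$.*

*In particular, a countable group satisfies the strong Baum–Connes conjecture if and only if it is K-amenable, and every countable K-amenable group satisfies the Baum–Connes conjecture with coefficients.*

A nontrivial finite cyclic group with the trivial family shows that $\mathcal F^c$ cannot be replaced by $\mathcal F$. For $\mathcal{FIN}$ and $\mathcal{VCYC}$ there is no difference. Lenhardt's theorem improves in both hypothesis and conclusion.

**Theorem B.**

1. *If some $G$-set with isotropy in $\mathcal F$ carries almost invariant probability measures, then $G$ satisfies the strong conjecture with respect to $\mathcal F^c$. Farrell–Hsiang groups have this property, even if the dimension bound is dropped and only the trivial subgroup of each finite quotient is tested.*
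2. *A Farrell–Hsiang group with respect to $\mathcal F$ satisfies the strong conjecture with respect to $\mathcal F$ itself.*

The method also decides when a $\gamma$-element exists.

**Theorem C.** *The group $G$ has a dual Dirac morphism if and only if some tempered class restricts to $1$ on every finite subgroup. If $G$ is torsion-free and $C^*_r(G)$ has a Fredholm module of index $d\neq0$, then $K_*(BG)\to K_*(C^*_rG)$ is injective after inverting $d$.*

Finally, it gives examples for which we know no earlier proof.

**Theorem D.** *Suppose that $G$ commensurates a subset $Y_0$ of a $G$-set, and that the stabilizers of all subsets commensurate with $Y_0$ are K-amenable. Then $G$ satisfies the strong Baum–Connes conjecture. So does every countable group of bijections of the real projective line given by elements of $PSL_2(\mathbb R)$ on finitely many half-open arcs.*

The proof rests on the following observation. The $n$-th tensor power of an unbounded Fredholm module, scaled by $n^{-1/2}$, is as nearly invariant as the original one. On the other hand, it asymptotically commutes with averages over the $n$ factors. In the limit these averages locate the module in a space on which $G$ acts with small stabilizers.

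Such averages are the mean-field observables of statistical mechanics [RW]. Their role here is that of the Bott–Dirac operators in [HK] and [Yu], although we use neither result. The division into a transfer and a stability theorem follows [BL] and [Le].

### Notation and conventions

All $C^*$-algebras are trivially graded. They are separable, except for those built from products, multiplier algebras or Calkin algebras. Their tensor products are maximal, so tensoring preserves short exact sequences. The category $KK^G$ is tensor triangulated and has countable sums [MN, BEL]. We put $S=C_0(0,1)$.

Hilbert spaces are separable and Hilbert modules are countably generated. We write $\mathbb K(M)$ and $\mathbb L(M)$ for the compact and the adjointable operators, and $\operatorname{Cal}(M)$ for the quotient. The set $\operatorname{Prob}(X)$ of probability measures on a countable set carries the $\ell^1$-topology. A map into it is continuous as soon as its coordinates are.

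### Organization

Sections 1 and 2 collect the tools. Section 3 derives the central theorem from two propositions, which are proved in Sections 4 and 5. Theorems A and C follow in Section 6, Theorem B in Section 7, and Theorem D in Section 8.

## 1. Equivariant KK-theory and families

We define $\langle\mathcal S\rangle$ as above for any set $\mathcal S$ of subgroups. An algebra is *$\mathcal S$-contractible* if it is zero in $KK^H$ for all $H\in\mathcal S$. Since $\operatorname{Ind}_H^GB\otimes A\cong\operatorname{Ind}_H^G(B\otimes A)$, the category $\langle\mathcal S\rangle$ is a tensor ideal, and its objects have zero tensor product with $\mathcal S$-contractible algebras.

**Proposition 1.1** ([MN], [Me, Theorem 3.16]). *If $\mathcal S$ is countable, there is an exact triangle $P\to\mathbb C\xrightarrow{u}N\to\Sigma P$ in which $P\in\langle\mathcal S\rangle$ and $N$ is $\mathcal S$-contractible.*

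Thus $A\in\langle\mathcal S\rangle$ if and only if $A\otimes N\cong0$. Moreover, $1_A\otimes u$ is invertible whenever $A$ is $\mathcal S$-contractible.

**Proposition 1.2** ([Kr]). *Both sides of $\mathrm A_{\mathcal F}$ are homological functors on $KK^G$ that preserve countable sums. For $A=\operatorname{Ind}_H^GB$, the map is isomorphic to the assembly map of $H$ for the family $\mathcal F\cap H$ with coefficients in $B$.*

Hence $\mathrm A_{\mathcal F}$ is bijective for $A\in\langle\mathcal F\rangle$. Nonseparable coefficients are handled by passing to the union of their separable invariant subalgebras.

**Proposition 1.3.** *If $L\le G$ has a subgroup of finite index in $\mathcal F$, then $\operatorname{Ind}_L^GB\in\langle\mathcal F^c\rangle$ for all $B$.*

*Proof.* Choose $L_0\in\mathcal F$ normal of finite index in $L$. For a finite group $F$, the object $\mathbb C$ lies in the localizing subcategory generated by the $C(F/Z)$ with $Z$ cyclic. This is [MNa, Theorem 3.1], based on [AK]. Take $F=L/L_0$, inflate to $L$, tensor with $B$, and induce to $G$. ∎

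For $x\in R(G)$, let $s_0$ be $x$ times the right shift on $\bigoplus_{n\ge0}\mathbb C$. The telescope $T=\mathbb C[x^{-1}]$ is defined by an exact triangle beginning with
$$\bigoplus_{n\ge0}\mathbb C\xrightarrow{1-s_0}\bigoplus_{n\ge0}\mathbb C\xrightarrow{c}T .$$
Let $e_0$ be the inclusion of the zeroth summand and put $\iota=ce_0$.

If $x$ acts invertibly on $A$, then $1_A\otimes\iota$ is invertible. This applies to $A=T$: since $x^2$ acts as zero on the cone of $x$, that cone has zero tensor product with $T$. For $x=1$ we have $T\cong\mathbb C$.

**Proposition 1.4.** *Let $N'$ be a $G$-algebra that is zero in $KK^H$, and let $M$ be a $G$-Hilbert $N'$-module. Every class in $K_*(\operatorname{Cal}(M)^H)$ vanishes in $K_*(\operatorname{Cal}(M\oplus M')^H)$ for some $G$-Hilbert module $M'$.*

*Proof.* Projections and unitaries over $\operatorname{Cal}(M)^H$ are odd and even $H$-equivariant Kasparov cycles. A cycle representing zero becomes operator homotopic to a degenerate cycle after adding a degenerate cycle ([BS, 5.11]; compare [Bl, 18.5.3]).

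So after enlarging $M$ by an $H$-module, our class comes from $K_*(\mathbb L(M)^H)$. That group vanishes once $M$ is replaced by $M^\infty$, by an Eilenberg swindle. Finally, every $H$-Hilbert module is a summand of the restriction of its induced module. ∎

## 2. Localizable representations

For a unitary representation on $V$, let $\mathcal D(V)$ be the space of positive operators of trace one, with the trace norm.

**Definition 2.1.** The representation is *$\mathcal F$-localizable* if there are a countable $G$-set $X$ with isotropy in $\mathcal F$ and a continuous equivariant map $\mathcal D(V)\to\operatorname{Prob}(X)$.

**Lemma 2.2.**

1. *Representations induced from members of $\mathcal F$ are $\mathcal F$-localizable.*
2. *Countable direct sums of $\mathcal F$-localizable representations are $\mathcal F$-localizable.*
3. *Representations whose matrix coefficients vanish at infinity are localizable for the trivial family.*

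*Proof.* (1) Send $\rho$ to the traces of its compressions to the summands indexed by $G/H$.

(2) Let $\mu_i$ be the given maps and $\rho_i$ the compressions of $\rho$. Use $\sum_i\operatorname{tr}(\rho_i)\,\mu_i(\rho_i/\operatorname{tr}\rho_i)$ on the disjoint union of the $G$-sets.

(3) Approximation by operators of finite rank shows that $\|g\cdot\rho-\rho\|_1\to2$ as $g\to\infty$. Choose a dense sequence $(\rho_i)$, and let $m_i$ be the number of $g$ with $\|g\cdot\rho_i-\rho_i\|_1<1$. Given $\rho$, assign to $(g,i)\in G\times\mathbb N$ the weight
$$2^{-i}m_i^{-1}\left(\tfrac12-\|\rho-g\cdot\rho_i\|_1\right)_+ .$$
For each $i$ at most $m_i$ weights are nonzero. The total weight is therefore finite, positive and continuous in $\rho$. Divide by it. ∎

**Lemma 2.3.** *Suppose that $x\in R(G)$ is represented on a representation weakly contained in an $\mathcal F$-localizable one. Then $x$ is represented by a pair $(V,D)$, where $V\ne0$ is graded and $\mathcal F$-localizable, $D$ is odd and self-adjoint with compact resolvent, and each $g\in G$ preserves the domain of $D$ with $gDg^{-1}-D$ bounded.*

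*Proof.* Let $\pi$ be an infinite multiple of the localizable representation. After adding a degenerate module, $x$ is given by two copies of a representation $\pi'$ weakly contained in $\pi$, and an essential unitary $U$ that essentially commutes with $\pi'$.

Voiculescu's theorem [HR, Chapter 3] gives an isometry $W$ with $W\pi'(g)-\pi(g)W$ compact for all $g$. Put $U'=WUW^*+1-WW^*$. The symmetry
$$\begin{pmatrix}0&W^*\\W&1-WW^*\end{pmatrix}$$
essentially commutes with $\pi'\oplus\pi$ and conjugates $U\oplus1$ to $1\oplus U'$. These two cycles are thus operator homotopic, so $x$ is represented on $\pi\oplus\pi$.

The Baaj–Julg construction ([BJ], [Bl, 17.11]), applied to $C^*(G)$ with total subset $G$, provides $D$ on the same space. ∎

## 3. The core of the argument

Everything will be deduced from one statement.

**Theorem 3.1.** *If $x\in R(G)$ is represented on a representation weakly contained in an $\mathcal F$-localizable one, then $\mathbb C[x^{-1}]\in\langle\mathcal F^c\rangle$.*

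By Lemma 2.2, this covers all $\mathcal F$-tempered classes. With $x=1$, part (3) of that lemma shows that it also contains the Higson–Kasparov theorem for countable groups.

### 3.1 The strategy of the proof

**Definition 3.2.** Let $X$ be a countable $G$-set. A *partition* of a $G$-algebra $Q$ over $X$ is a family $(\psi_z)_{z\in X}$ of positive central multipliers with $g(\psi_z)=\psi_{gz}$, such that the ideals
$$Q_\Phi=\Big\{q:\ \psi_zq=0\text{ for }z\notin\Phi,\ \sum_{z\in\Phi}\psi_zq=q\Big\},\qquad\Phi\subset X\text{ finite},$$
have dense union.

A partition of $Q$ gives one of $Q\otimes B$ for every $G$-algebra $B$.

Choose $(V,D)$ as in Lemma 2.3, and let $X$ be the $G$-set that localizes $V$. Put $A_0=\bigoplus_{n\ge0}\mathbb K(V^{\otimes n})$. We identify $A_0$ with $\bigoplus_{n\ge0}\mathbb C$ in $KK^G$ by Morita equivalence.

**Proposition 3.3 (Transfer).** *There are a $G$-algebra $A$ containing $A_0$ as an ideal, with inclusion $j$, and classes $\xi\in KK^G(\mathbb C,A)$ and $s\in KK^G(A,A)$, such that $A/A_0$ has a partition over $X$ and*
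$$sj=js_0,\qquad(1-s)\xi=je_0 .$$

Let $\mathcal S$ be the set of stabilizers of nonempty finite subsets of $X$. Let $u\colon\mathbb C\to N$ be as in Proposition 1.1.

**Proposition 3.4 (Stability).** *If $j\colon A_0\to A$ is the inclusion of any invariant ideal whose quotient has a partition over $X$, then*
$$j_*\colon KK^G(\mathbb C,A_0\otimes N)\to KK^G(\mathbb C,A\otimes N)$$
*is bijective.*

### 3.2 The diagram

*Proof of Theorem 3.1, granting both propositions.* We work in the commutative diagram
$$\begin{array}{ccccc}
A_0\otimes N&\xrightarrow{\,1-s_0\,}&A_0\otimes N&\xrightarrow{\ c\ }&T\otimes N\\
\downarrow j&&\downarrow j\\
A\otimes N&\xrightarrow{\ 1-s\ }&A\otimes N .
\end{array}$$
Since $j_*$ is surjective, $\xi\otimes u=j\delta$ for some $\delta$. Then
$$j(1-s_0)\delta=(1-s)(\xi\otimes u)=j(e_0\otimes u).$$
Since $j_*$ is injective, $(1-s_0)\delta=e_0\otimes u$. Applying $c$ gives $\iota\otimes u=0$.

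By Section 1, the morphism $1_{T\otimes N}\otimes\iota\otimes u$ is invertible. As it is also zero, $T\otimes N\cong0$, so $T\in\langle\mathcal S\rangle$. Every member of $\mathcal S$ has a subgroup of finite index that fixes a point of $X$. Proposition 1.3 now gives $T\in\langle\mathcal F^c\rangle$. ∎

## 4. The transfer

This section proves Proposition 3.3.

### 4.1 Tensor powers

Let $\varepsilon$ be the grading operator of $V$. On $V^{\otimes n}$ we write $b_{(i)}$ for an operator $b$ placed in the $i$-th factor. If $b$ is odd, we put $\varepsilon$ in all earlier factors. For odd self-adjoint $b$ the operators $b_{(i)}$ anticommute, so
$$\Big(\sum_it_ib_{(i)}\Big)^2=\sum_it_i^2\,b_{(i)}^2\qquad(t_i\in\mathbb R).\tag{4.1}$$

For $1\le i\le n$ and $r\in[0,1]$, define weights
$$w^0_{n,i}=2^{-i}+n^{-1/2},\qquad w^1_{n,1}=1,\qquad w^1_{n,i}=w^0_{n-1,i-1}\ \ (i\ge2),$$
and $w^r=(1-r)w^0+rw^1$. They satisfy
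$$\tfrac12w^0\le w^r\le2w^0,\qquad\sum_i(w^r_{n,i})^2\le12 .$$
The term $n^{-1/2}$ is the essential one. The term $2^{-i}$ only serves to make $w^0$ and $w^1$ comparable.

Put $D^r_n=\sum_iw^r_{n,i}D_{(i)}$ and $D^r_0=0$. The operator $D^r_n$ preserves the finite-dimensional joint eigenspaces of the $D_{(i)}^2$. By (4.1), it is self-adjoint on $\bigcap_i\operatorname{dom}D_{(i)}$ and has compact resolvent. For $n\ge1$,
$$D^1_n=D\otimes1+\varepsilon\otimes D^0_{n-1}.\tag{4.2}$$

We write $\mathbf D^r=(D^r_n)_n$, $h^r=(1+(\mathbf D^r)^2)^{-1}$ and $h=h^0$. For an even compact operator $a$ on $V$, define the sequence $m(a)$ by
$$m(a)_n=\frac1n\sum_{i=1}^na_{(i)},\qquad m(a)_0=0 .$$
Let $p_\lambda$ be the spectral projection of $D^2$ for $[0,\lambda]$. It is even and has finite rank.

**Lemma 4.1.**

1. *We have $h/4\le h^r\le4h$, and the resolvents of $\mathbf D^r$ are norm continuous in $r$.*
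2. *We have $\|g\mathbf D^rg^{-1}-\mathbf D^r\|\le4\|gDg^{-1}-D\|$.*
3. *The commutators of $m(a)_n$ with $m(a')_n$, and with the resolvents of $D^r_n$, tend to zero in norm as $n\to\infty$.*
4. *For $n\ge1$ we have $\|(1-m(p_\lambda)_n)h_n\|\le1/\lambda$.*

*Proof.* (1) The inequalities follow from (4.1). So does the estimate
$$\|(D^r_n-D^{r'}_n)\zeta\|\le2|r-r'|\,\|D^{r'}_n\zeta\| ,$$
which gives continuity by the resolvent identity.

(2) Apply (4.1) to $b=gDg^{-1}-D$.

(3) First, $[m(a)_n,m(a')_n]=\frac1nm([a,a'])_n$. For the second assertion we may assume by density that $a=p_\lambda ap_\lambda$. Then $[D,a]$ is bounded, and
$$\|[D^r_n,m(a)_n]\|\le\frac1n\sum_iw^r_{n,i}\,\|[D,a]\|\le\frac{2(1+\sqrt n)}n\|[D,a]\| .$$

(4) The operators involved commute, and
$$(D^0_n)^2\ge\frac1n\sum_iD_{(i)}^2\ge\lambda\,(1-m(p_\lambda)_n).\qquad∎$$

### 4.2 The algebra $A$

Let $\Pi=\prod_{n\ge0}\mathbb K(V^{\otimes n})$ be the algebra of bounded sequences. Define $\sigma\colon\mathbb K(V)\otimes\Pi\to\Pi$ by $\sigma(k\otimes b)_n=k\otimes b_{n-1}$, with zeroth entry $0$.

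Let $\mathfrak B$ consist of the $b\in\Pi$ that lie in the hereditary subalgebra generated by $h$ and commute modulo $A_0$ with all $m(a)$. This $C^*$-algebra contains $A_0$. By Lemma 4.1(1) and (3), it contains $f(\mathbf D^r)$ for all $f\in C_0(\mathbb R)$. It is stable under the following operations.

* **The action of $G$.** We have $g(m(a))=m(g(a))$. By Lemma 4.1(2), $g(h)$ lies between two positive multiples of $h$.
* **Multiplication by $(\varepsilon^{\otimes n})_n$ and by $m(a)$.** The first element commutes with $h$ and all $m(a')$. For the second, use Lemma 4.1(3) and $m(a)b\equiv bm(a)$ modulo $A_0$.
* **The maps $b\mapsto\sigma(k\otimes b)$.** The first tensor factor contributes $O(1/n)$ to $m(a)_n$. Moreover, (4.1) and (4.2) give
$$(h^1)^2\le\sigma\big((1+D^2)^{-1}\otimes h\big)\le h^1\quad\text{in the entries }n\ge1.\tag{4.3}$$

Let $A$ be the smallest $C^*$-subalgebra of $\mathfrak B$ that contains $A_0$ and all $f(\mathbf D^r)$ and is stable under these operations. It is separable, and each $h^r$ is strictly positive in it.

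**Lemma 4.2.** *The quotient $Q=A/A_0$ has a partition over $X$.*

*Proof.* Each $m(a)$ is a central multiplier of $Q$. In an irreducible representation with kernel $J$ it acts by a scalar $\operatorname{tr}(\rho_Ja)$, where $\rho_J$ is an even positive operator of trace at most one.

The image of $h$ in this representation is nonzero. Lemma 4.1(4) therefore gives $\operatorname{tr}(\rho_Jp_\lambda)\to1$ as $\lambda\to\infty$, so $\rho_J\in\mathcal D(V)$.

The map $J\mapsto\rho_J$ is equivariant, and it is weak-$*$ continuous by the Dauns–Hofmann theorem. On $\mathcal D(V)$ the weak-$*$ and norm topologies agree. Since $V$ is localizable, we obtain a continuous equivariant map $\operatorname{Prim}Q\to\operatorname{Prob}(X)$.

Compose it with the map that sends $\mu$ to the normalization of $(\mu-\frac12\max\mu)_+$. Near a given $\mu$, the resulting measures are all supported in the finite set $\{z:\mu(z)>\frac14\max\mu\}$. The coordinates $\psi_z$ thus form a locally finite equivariant partition of unity on $\operatorname{Prim}Q$. By Dauns–Hofmann they are central multipliers.

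For $q\ge0$ and $\eta>0$, the element $(q-\eta)_+$ vanishes outside the compact set $\{J:\|q+J\|\ge\eta\}$. It therefore lies in some $Q_\Phi$. ∎

### 4.3 The classes $\xi$ and $s$

Regard $A$ as a Hilbert module over itself, graded by left multiplication with $(\varepsilon^{\otimes n})_n$. By Lemma 4.1(1), the formula $f\mapsto(f(\mathbf D^r))_r$ defines a nondegenerate homomorphism $C_0(\mathbb R)\to C([0,1],A)$.

Hence $F^r=\mathbf D^r(h^r)^{1/2}$ defines an odd self-adjoint multiplier of $C([0,1],A)$, and $1-(F^r)^2=h^r$. We have the strongly convergent formula
$$F^r=\frac1\pi\int_0^\infty\big((\mathbf D^r+i\kappa)^{-1}+(\mathbf D^r-i\kappa)^{-1}\big)\,dt,\qquad\kappa=\sqrt{1+t^2}.$$
The integrand lies in $C([0,1],A)$. By Lemma 4.1(2), applying $g$ changes it by $O(\kappa^{-2})$ in norm. So $(g(F^r)-F^r)_r\in C([0,1],A)$.

Thus $(A,F^r)$ is a homotopy of equivariant Kasparov cycles. Let $\xi$ be its class.

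In the same way, $D$ defines a class $\hat x\in KK^G(\mathbb C,\mathbb K(V))$, which corresponds to $x$ under Morita equivalence. Put $s=\sigma\circ(\hat x\otimes1_A)$. The same formula on $A_0$ gives $x$ times the shift, so $sj=js_0$.

The exterior product $\hat x\otimes\xi$ is represented on $\mathbb K(V)\otimes A$ by $D\otimes1+\varepsilon\otimes\mathbf D^0$ [BJ]. By (4.3), $\sigma$ maps $\mathbb K(V)\otimes A$ nondegenerately into the summand $A_{\ge1}=\{b\in A:b_0=0\}$. By (4.2), it carries this operator to $\mathbf D^1$. Consequently
$$s\xi=[A_{\ge1},F^1]=\xi-je_0 .$$
This completes the proof of Proposition 3.3. ∎

## 5. Stability

The extension in Proposition 3.4 need not be equivariantly semisplit, so we cannot invoke the long exact sequence. Instead we adapt Skandalis's proof of half-exactness [Sk]: we construct an operator homotopy over the quotient and lift it. Here $X$, $\mathcal S$, $N$ and $u$ are as in Section 3.

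**Proposition 5.1.** *Let $0\to I\to B\to Q\to0$ be an extension of $G$-algebras. Suppose that $I\cong0$ in $KK^G$ and that $Q$ has a partition over $X$. Then $y\otimes u=0$ for every $y\in KK^G(\mathbb C,B)$.*

*Proof of Proposition 3.4, granting Proposition 5.1.* The mapping cone $C_j$ has the contractible ideal $C_0([0,1),A_0)$, with quotient $S\otimes(A/A_0)$. Proposition 5.1 therefore applies to $B=C_j\otimes N$ and to its suspension.

For these algebras $1_B\otimes u$ is invertible. Hence $KK^G_*(\mathbb C,C_j\otimes N)=0$, and the Puppe sequence gives the claim. ∎

We need two lemmas. Let $\Delta$ be the space of finitely supported probability measures on $X$, viewed as the full simplicial complex on $X$.

**Lemma 5.2.** *Let $N'$ be $\mathcal S$-contractible, let $M_0$ be a $G$-Hilbert $N'$-module, and let $p\in\operatorname{Cal}(M_0)^G$ be a projection. There are a $G$-Hilbert module $M_1$ and an equivariant map $v\colon\Delta\to\operatorname{Cal}(M_0\oplus M_1)$, norm continuous on each simplex, such that*
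$$v(\mu)^*v(\mu)=p\oplus1,\qquad v(\mu)v(\mu)^*=0\oplus1 .$$

*Proof.* Barycentric subdivision makes $\Delta$ a $G$-CW-complex with countably many cells. Their stabilizers are contained in members of $\mathcal S$. We attach one orbit of cells at a time. At each step we may enlarge $M_1$, replacing the part of $v$ already defined by $v\oplus1$.

Consider a $0$-cell with stabilizer $H$. By Proposition 1.4, $[p]$ vanishes in $K_0(\operatorname{Cal}(M_0\oplus M')^H)$ for some $M'$. So an $H$-invariant partial isometry of the required kind exists after adding finitely many copies of $M_0\oplus M'$ to $M_1$.

Now consider a $k$-cell with $k\ge1$ and stabilizer $H$, and fix a boundary point $\mu_0$. On the boundary, $\mu\mapsto v(\mu)v(\mu_0)^*$ is a based map from a $(k-1)$-sphere to the unitary group of $\operatorname{Cal}(M_1)^H$. Its stable homotopy class lies in $K_k(\operatorname{Cal}(M_1)^H)$. By Proposition 1.4, it becomes null-homotopic after enlarging $M_1$. Multiplying the null-homotopy by $v(\mu_0)$ extends $v$ over the cell.

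In both cases extend $v$ equivariantly to the orbit. At the end, let $M_1$ be the sum of all modules that were added. ∎

**Lemma 5.3.** *An equivariant surjection $\pi\colon E\to E'$ of separable $G$-algebras induces a surjection $(\mathcal M(E)/E)^G\to(\mathcal M(E')/E')^G$, where $\mathcal M$ denotes the multiplier algebra.*

*Proof.* The extension of $\pi$ to multiplier algebras is surjective. Let $t\in\mathcal M(E)$ lift an element that is invariant modulo $E'$. Then $g(t)-t=b_g+m_g$ with $b_g\in E$ and $\pi(m_g)=0$.

By [Ka, Lemma 1.4], $E$ and $\ker\pi$ have asymptotically invariant approximate units. Taking square roots of successive differences in the first, we obtain $d_n\in E_+$ with $\sum d_n^2=1$ strictly and $\sum_n\|g(d_n)-d_n\|<\infty$ for every $g$.

Since $d_nm_g\in\ker\pi$, we can choose positive contractions $u_n\in\ker\pi$ such that, for every $g$,
$$\sum_n\big(\|g(u_n)-u_n\|+\|(1-u_n)d_nm_g\|\big)<\infty .$$
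The strictly convergent sum $L=\sum d_n(1-u_n)d_n$ satisfies $\pi(L)=1$, $g(L)-L\in E$ and $Lm_g\in E$. Thus $Lt$ is a lift that is invariant modulo $E$. ∎

*Proof of Proposition 5.1.*

**Step 1: a null-homotopy of $u$ parametrized by $\Delta$.** Regard $u$ as an odd class with values in $N'=S\otimes N$. It is given by a projection $p\in\operatorname{Cal}(M_0)^G$.

Apply Lemma 5.2 and put $M=M_0\oplus M_1\oplus M_1$. We view $v$ as mapping the first two summands to the third. The Bartle–Graves theorem lifts $v$ to a bounded map $\tilde v\colon\Delta\to\mathbb L(M)$ that is continuous on each simplex.

Choose a self-adjoint lift $\tilde p$ of $p$, and put $P_0=\tilde p\oplus1\oplus0$ and $P_1=0\oplus0\oplus1$. For $0\le\tau\le\pi/2$ define
$$\Theta_\tau(\mu)=2\big(\cos^2\!\tau\,P_0+\sin^2\!\tau\,P_1+\sin\tau\cos\tau\,(\tilde v(\mu)+\tilde v(\mu)^*)\big)-1 .$$
The operators $\Theta_\tau(\mu)^2-1$ and $g(\Theta_\tau(\mu))-\Theta_\tau(g\mu)$ are compact. The dependence on $\tau$ is norm continuous, uniformly in $\mu$. At both ends there is no dependence on $\mu$. The cycle $(M,\Theta_0)$ represents $u$, and $\Theta_{\pi/2}$ is an invariant symmetry.

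**Step 2: evaluation on the partition.** For finite $\Phi\subset X$, the $\psi_z$ make $Q_\Phi$ an algebra over the simplex $\Delta(\Phi)$. Hence $C(\Delta(\Phi),\mathbb L(M))$ acts on $Q_\Phi\otimes M$, compatibly as $\Phi$ grows.

A bounded map $f\colon\Delta\to\mathbb L(M)$ that is continuous on each simplex therefore defines an operator $\hat f$ on $Q\otimes M$. The assignment $f\mapsto\hat f$ is an equivariant $*$-homomorphism, and $\hat f$ commutes with $Q$. If $f$ has compact values, then $q\hat f$ is compact for all $q\in Q$.

Let $(\mathcal E,F)$ represent $y$, with $F$ self-adjoint and grading operator $\varepsilon$. Let $\mathcal E_Q$ be the quotient module over $Q$. Then $\hat f$ acts on
$$\mathcal E_Q\otimes M=\mathcal E_Q\otimes_Q(Q\otimes M)$$
and commutes with $\mathbb L(\mathcal E_Q)\otimes1$. If $f$ has compact values, $(\mathbb K(\mathcal E_Q)\otimes1)\hat f$ consists of compact operators.

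**Step 3: products.** Let $\Theta$ be one of the operators $\hat\Theta_\tau$. Call an operator $0\le L\le1$ on $\mathcal E_Q\otimes M$ *admissible* for $\Theta$ if the following hold modulo compact operators:

* $L$ is invariant and commutes with $\varepsilon\otimes1$, $F\otimes1$ and $\Theta$;
* $L$ annihilates $\mathbb K(\mathcal E_Q)\otimes1$;
* $1-L$ annihilates $\Theta^2-1$ and every $g(\Theta)-\Theta$.

The admissible operators form a convex set. For each of them,
$$F\,\sharp_L\,\Theta=L^{1/2}(F\otimes1)+(1-L)^{1/2}(\varepsilon\otimes1)\Theta$$
is an invariant symmetry modulo compact operators.

We use the same terminology on $\mathcal E\otimes M$ for the constant operator $1\otimes\Theta_0$. Kasparov's technical theorem [Ka, Theorem 1.4] gives an admissible $L_0$ there. The operator $Z=F\,\sharp_{L_0}(1\otimes\Theta_0)$ represents $y\otimes u$, and the image of $L_0$ over $Q$ is admissible for $\hat\Theta_0$.

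By Step 2, the technical theorem also gives a single operator $L_1$ on $\mathcal E_Q\otimes M$ that is admissible for all $\hat\Theta_\tau$. Finally, $0$ is admissible for $\hat\Theta_{\pi/2}$.

Now move linearly from the image of $L_0$ to $L_1$, then move $\tau$ from $0$ to $\pi/2$, and then move $L_1$ linearly to $0$. This gives a norm continuous path of symmetries in $\operatorname{Cal}(\mathcal E_Q\otimes M)^G$. It runs from the image of $Z$ to the image of the invariant symmetry
$$W=\varepsilon\otimes\Theta_{\pi/2}\in\mathbb L(\mathcal E\otimes M).$$

**Step 4: lifting.** By Lemma 5.3, the map $\operatorname{Cal}(\mathcal E\otimes M)^G\to\operatorname{Cal}(\mathcal E_Q\otimes M)^G$ is surjective. Paths of symmetries lift along surjections of unital $C^*$-algebras, with prescribed initial point.

So $y\otimes u$ is represented by a self-adjoint operator $Z'$ whose image over $Q$ agrees with that of $W$ modulo compact operators. After a compact perturbation of $Z'$, the two images are equal.

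Then $(Z')^2-1$ and all $g(Z')-Z'$ are compact and vanish over $Q$. They are therefore compact operators of the submodule $M_I=(\mathcal E\otimes M)(I\otimes N')$. The module of paths in $\mathcal E\otimes M$ that start in $M_I$ is a homotopy between $(M_I,Z')$ and $(\mathcal E\otimes M,Z')$. Hence $y\otimes u$ comes from $KK^G_1(\mathbb C,I\otimes N')=0$. ∎

Theorem 3.1 is now proved.

## 6. The converse and rational results

The next proposition is the version for families of the known implication from $\gamma=1$ to K-amenability.

**Proposition 6.1.** *A class $x\in R(G)$ that factors through an object of $\langle\mathcal F^c\rangle$ is $\mathcal F$-tempered.*

*Proof.* A representation embeds into the one induced from its restriction to a subgroup of finite index. So it suffices to show that $x$ is $\mathcal F^c$-tempered.

Write $x=b\circ a$ with $a\colon\mathbb C\to P$ and $b\colon P\to\mathbb C$. The object $P$ lies in $\langle\mathcal S\rangle$ for some nonempty countable $\mathcal S\subset\mathcal F^c$. Put $X=\coprod_{H\in\mathcal S}G/H$, and let $A\rtimes_XG$ be the image of $A\rtimes_{\max}G$ in the multiplier algebra of $(A\otimes c_0(X))\rtimes_{\max}G$.

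The norm of $f\in C_c(G,A)$ in this algebra is the supremum of $\|1_\Phi f1_\Phi\|$ over finite $\Phi\subset X$. Hence $\rtimes_X$ inherits from $\rtimes_{\max}$ the functoriality for equivariant completely positive maps.

A crossed product with this property preserves ideals and descends to a functor $KK^G\to KK$ [BEW, Sections 4 and 6]. Thus $\rtimes_X$ preserves direct sums and semisplit extensions. The algebras $A$ for which the quotient map
$$q_A\colon A\rtimes_{\max}G\to A\rtimes_XG$$
is a $KK$-equivalence therefore form a localizing subcategory.

Suppose $A=\operatorname{Ind}_H^GB$ with $H\in\mathcal S$. Restriction to the diagonal is an equivariant surjection $A\otimes c_0(X)\to A$, and it provides an inverse of $q_A$. So $q_P$ is a $KK$-equivalence.

Let $\epsilon$ be the trivial character of $C^*(G)$. In $R(G)=KK(C^*(G),\mathbb C)$ we obtain
$$x=\epsilon\circ(b\rtimes_{\max}G)\circ q_P^{-1}\circ(a\rtimes_XG)\circ q_{\mathbb C}.$$
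So $x$ comes from a Fredholm module over $\mathbb C\rtimes_XG$. Representations of $c_0(X)\rtimes_{\max}G$ restrict to sums of representations of $G$ induced from members of $\mathcal S$. Every representation of $\mathbb C\rtimes_XG$ is weakly contained in such a sum. ∎

*Proof of Theorem A.* If $1$ is $\mathcal F$-tempered, then Theorem 3.1 gives $\mathbb C\in\langle\mathcal F^c\rangle$. This tensor ideal is then all of $KK^G$. The converse is Proposition 6.1.

For the trivial family, $\langle\mathcal F^c\rangle=\langle\mathcal{FIN}\rangle$ by Proposition 1.3. The assertion about assembly follows from Proposition 1.2. ∎

*Proof of Theorem C.* Let $\mathsf D\colon P\to\mathbb C$ be the Dirac morphism, that is, the map of Proposition 1.1 for $\mathcal{FIN}$. A dual Dirac morphism is a class $\eta$ with $\eta\mathsf D=1_P$ [MN]. If it exists, then $\gamma=\mathsf D\eta$ restricts to $1$ on finite subgroups, and it is tempered by Proposition 6.1.

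Conversely, let $x$ be tempered and restrict to $1$ on finite subgroups. By Theorem 3.1, $T=\mathbb C[x^{-1}]$ lies in $\langle\mathcal{FIN}\rangle$. The cone of $\iota\mathsf D\colon P\to T$ lies in $\langle\mathcal{FIN}\rangle$ and is $\mathcal{FIN}$-contractible, so it is zero. Put $\eta=(\iota\mathsf D)^{-1}\iota$.

Finally, let $G$ be torsion-free, let $x$ be tempered of index $d\ne0$, and put $U=\mathbb C[d^{-1}]$. The map $1_U\otimes\iota\colon U\to U\otimes T$ is a nonequivariant $KK$-equivalence, so it induces an isomorphism on the domain of the assembly map. Assembly is bijective for $U\otimes T$. By naturality it is injective for $U$, which is the claim. ∎

**Remark 6.2.** The torsion-free group constructed in [OAI] has a class of infinite order in the kernel of its assembly map. By Theorem C, every Fredholm module over its reduced $C^*$-algebra has index zero.

## 7. Farrell–Hsiang groups

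We recall the condition from [Le]. Equip $G$ with a word metric. One requires a number $d$ and, for every $n$, a finite quotient $F_n$ of $G$ with the following property.

Let $H$ be the preimage of an elementary subgroup of $F_n$. Then there are a simplicial $H$-complex $E_H$, of dimension at most $d$ and with isotropy in $\mathcal F$, and an $H$-map $f_H\colon G\to E_H$. This map sends points at distance at most $n$ to points at $\ell^1$-distance at most $1/n$.

Let $Z_n=\coprod_HG/H$ and $Y_n=\coprod_HG\times_HE_H$. Define $f_n\colon Z_n\to Y_n$ by $f_n(aH)=[a,f_H(a^{-1})]$. Then
$$\|gf_n(z)-f_n(gz)\|_1\le1/n\qquad\text{for }|g|\le n.\tag{7.1}$$
We may shrink $Y_n$ to a countable invariant subcomplex containing the image.

*Proof of Theorem B(1).* Square roots of almost invariant measures on $X$ are almost invariant vectors in $\ell^2(X)$. Thus $1$ is $\mathcal F$-tempered, and Theorem A applies.

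For a Farrell–Hsiang group, let $H$ be the kernel of $G\to F_n$ and average the measures $f_n(z)$ over $z\in G/H$. By (7.1), the averages are almost invariant measures on the set of vertices. No dimension bound is used. ∎

For the second part we combine Brauer induction, as in [Le], with an explicit null-homotopy.

*Proof of Theorem B(2).* Let $X$ be the set of all simplices of all $Y_n$. Its isotropy lies in $\mathcal F$. Put
$$N_1=\{\varphi\in C_0([0,1),\mathbb K(\ell^2X\oplus\mathbb C)):\varphi(0)\in c_0(X)\}.$$
Let $e_*$ be the projection onto $\mathbb C$, and define $\omega\colon S\to N_1$ by $\omega(\varphi)=\varphi e_*$.

The cone of $\omega$ in $KK^G$ is $c_0(X)$, so the cone of every $\omega^{\otimes k}$ lies in $\langle\mathcal F\rangle$. If $\omega^{\otimes k}=0$, then $\mathbb C$ is a retract of this cone, up to suspension. We show that $\omega^{\otimes(2d+2)}=0$. Write $\alpha=\omega^{\otimes(d+1)}$.

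**Null-homotopies over $Y_n$.** For $z\in X$, define a null-homotopy $\omega_{z,\tau}$ of $\omega$, with $\tau\in[0,1]$, as follows. First rotate $e_*$ to the projection onto $\delta_z$, then slide $\varphi$ off the left end of $[0,1)$. We have $g\circ\omega_{z,\tau}=\omega_{gz,\tau}$, and continuity in $\tau$ is uniform in $z$.

For $y\in Y_n$, order the barycentric coordinates as $y_0\ge\dots\ge y_d\ge y_{d+1}=0$. Put
$$\lambda_i(y)=\min\{1,(d+1)^2(y_i-y_{i+1})\}.$$
Since $\sum_i(i+1)(y_i-y_{i+1})=1$, some $\lambda_i(y)$ equals $1$. If $\lambda_i(y)>0$, let $z_i(y)$ be the simplex spanned by the $i+1$ heaviest vertices. Then
$$\Omega_{y,\tau}=\bigotimes_{i=0}^d\omega_{z_i(y),\,\tau\lambda_i(y)}$$
is a null-homotopy of $\alpha$, equivariant in $y$. A factor with $\lambda_i(y)=0$ is understood to be $\omega$.

Evaluated on a fixed function, $\Omega_{y,\tau}$ is uniformly continuous in $y$, uniformly in $\tau$ and $n$. Indeed, if $z_i(y)\ne z_i(y')$, then both $i$-th gaps are at most $\|y-y'\|_1$.

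**Brauer induction.** Brauer's theorem gives finite-dimensional unitary representations $W_n^\pm=\bigoplus_{z\in Z_n}W^\pm_z$ with $gW^\pm_z=W^\pm_{gz}$ and $W_n^+\cong\mathbb C\oplus W_n^-$. The homomorphisms
$$\bigoplus_{z\in Z_n}\Omega_{f_n(z),\tau}\otimes1_{W^\pm_z}$$
are null-homotopies of $\alpha\otimes1_{W_n^\pm}$. By (7.1), they are asymptotically equivariant as $n\to\infty$, uniformly in $\tau$.

Let $r$ be a reflection of $S^{\otimes(d+1)}$. Since $\mathrm{id}\oplus r$ is null-homotopic, $\alpha\oplus0$ is equivariantly homotopic to $(\alpha\otimes1_{W_n^+})\oplus(\alpha r\otimes1_{W_n^-})$.

Concatenating, we obtain asymptotically equivariant null-homotopies $\alpha^n_\tau$ of $\alpha$. They take values in $B=N_1^{\otimes(d+1)}\otimes\mathbb K(W)$, where $W=\mathbb C\oplus\bigoplus_n(W_n^-\oplus W_n^-)$.

**Interpolation.** For $t\in[n,n+1]$ put
$$a(t)=\min\{1,2(n+1-t)\},\qquad b(t)=\min\{1,2(t-n)\}.$$
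Let $\beta_{t,\tau}$ be the tensor product of $\alpha^n_{\tau a(t)}$ and $\alpha^{n+1}_{\tau b(t)}$, with the even superscript placed first. This is a continuous family of null-homotopies of $\alpha\otimes\alpha$, asymptotically equivariant as $t\to\infty$.

Choose a unitary matrix $w$ generating $K_1(S^{\otimes(2d+3)})$, with scalar part $1$. Put $w_{t,\tau}=(\beta_{t,\tau}\otimes\mathrm{id}_S)(w)$. The multiplier
$$1+\min\{1,t-1\}\,(w_{t,\tau}-1)$$
is unitary and invariant modulo matrices over $C_0((1,\infty)\times[0,1],B\otimes B\otimes S)$. It is therefore a homotopy of equivariant Kasparov cycles. At $\tau=0$ it is the image of the Bott generator under $\alpha\otimes\alpha$, and at $\tau=1$ it is degenerate. Hence $\alpha\otimes\alpha=0$ in $KK^G$. ∎

## 8. Inheritance properties and examples

**Proposition 8.1.** *Let $G$ be K-amenable relative to $\mathcal F$.*

1. *If all members of $\mathcal F^c$ satisfy the Baum–Connes conjecture with coefficients, so does $G$.*
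2. *If all members of $\mathcal F$ are K-amenable, so is $G$.*

*In particular, K-amenability passes to extensions, and from a co-amenable subgroup to the whole group.*

*Proof.* Part (1) follows from Theorem A and Proposition 1.2.

For (2), we first show that a group $L$ is K-amenable if it has a K-amenable normal subgroup $L_0$ of finite index $m$. Choose a homotopy from the trivial $L_0$-module $\mathbb C$ to a tempered module, and make it unbounded by [BJ].

Its $m$-th graded tensor power over $C[0,1]$, with operator $\sum_iD_{(i)}$, is equivariant for $L_0\wr S_m$. Restrict it along the standard embedding $L\to L_0\wr S_m$. One end is the trivial module. The other is tempered on $L_0$, and hence on $L$.

By Theorem A, all members of $\mathcal F^c$ now satisfy the strong conjecture. Therefore $KK^G=\langle\mathcal F^c\rangle\subset\langle\mathcal{FIN}\rangle$, and $G$ is K-amenable.

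For an extension, inflate a tempered module from the quotient. This shows that the group is K-amenable relative to the subgroups of the kernel. For a co-amenable subgroup, use Theorem B(1). ∎

**Proposition 8.2.** *Suppose that $G$ commensurates $Y_0\subset Y$. Let $\mathcal F$ be the family generated by the stabilizers of the sets commensurate with $Y_0$. Then $G$ is K-amenable relative to $\mathcal F$.*

*Proof.* Replacing $Y$ by the invariant set $\bigcup_g(gY_0\triangle Y_0)$, we may assume that $Y$ is countable. Let $X$ be the set of subsets commensurate with $Y_0$.

For $0<t<1$, choose unit vectors $\eta_0,\eta_1\in\mathbb C^2$ with $\langle\eta_0,\eta_1\rangle=t$. Let $V_t$ be the infinite tensor product of copies of $\mathbb C^2$, indexed by $Y$, in which the vectors
$$\zeta_Z=\bigotimes_{y\in Y}\eta_{1_Z(y)},\qquad Z\in X,$$
are total. The group permutes the factors, and $\zeta_{Y_0}$ becomes almost invariant as $t\to1$. By Theorem 3.1, Lemma 2.2(2) and Theorem A, it suffices to show that $V_t$ is $\mathcal F$-localizable.

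Choose a self-adjoint matrix $a$ with $\langle a\eta_i,\eta_i\rangle=i$ for $i=0,1$. For $\rho\in\mathcal D(V_t)$ put $f_\rho(y)=\operatorname{tr}(\rho\,a_{(y)})$. The map $\rho\mapsto f_\rho$ is equivariant, and Lipschitz for the supremum norm.

If $\rho$ is supported on the span of finitely many $\zeta_Z$, then $f_\rho-1_{Y_0}$ has finite support. So this difference lies in $c_0(Y)$ for every $\rho$.

Send $\rho$ to the distribution of the set $\{f_\rho>\theta\}\in X$, where $\theta$ is uniform in $[\frac13,\frac23]$. The mass of $Z$ is three times the length of the part of this interval lying above $\sup_{Y\setminus Z}f_\rho$ and below $\inf_Zf_\rho$. This depends continuously on $\rho$. ∎

Taking for $Y$ the set of half-spaces, one can apply this to actions on CAT(0) cube complexes of any dimension.

*Proof of Theorem D.* The first assertion follows from Propositions 8.1 and 8.2 and Theorem A. For the second we use Cornulier's commensurating action and its invariant projective structures [Co].

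Let $\Gamma=PSL_2(\mathbb R)$, and let $g_\pm(x)\in\Gamma$ be the one-sided germs of $g\in G$ at $x$. Let $Y=\mathbb P^1\times\Gamma$. We think of $(x,\gamma)$ as a joint that attaches the left side of $x$ to the right side of $\gamma x$, and call $x$ and $\gamma x$ its left and right endpoints. The formula
$$g(x,\gamma)=\big(g_-(x)x,\ g_+(\gamma x)\,\gamma\,g_-(x)^{-1}\big)$$
defines an action that commensurates $Y_0=\mathbb P^1\times\{1\}$.

Let $H$ stabilize a set $Z$ commensurate with $Y_0$. Remove from $Z$ the finitely many joints that share their left endpoint, or their right endpoint, with another joint of $Z$. The remaining set $Z'$ is $H$-invariant.

Cut $\mathbb P^1$ at the finitely many $x$ with $(x,1)\notin Z'$, and reglue along the joints in $Z'\setminus Y_0$. The result is an oriented projective $1$-manifold with finitely many components, whose points are the elements of $Z'$. In the chart at $(x,\gamma)$, an element $g\in H$ is given by $g_-(x)$ on both sides. Thus $H$ acts faithfully by orientation-preserving projective automorphisms.

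A subgroup of finite index in $H$ embeds into the product of the automorphism groups of the components. Let $C$ be a component. The developing map identifies its universal cover with an interval in the universal cover of $\mathbb P^1$. Its automorphism group is therefore $\Lambda/\pi_1(C)$, where $\Lambda\subset\widetilde\Gamma$ centralizes $\pi_1(C)$.

If $\pi_1(C)$ is not central in $\widetilde\Gamma$, then $\Lambda$ is solvable. Otherwise $\Lambda/\pi_1(C)$ has a cyclic normal subgroup whose quotient embeds into $\Gamma$. Countable subgroups of $\Gamma$ are a-T-menable [GHW], hence K-amenable. By Proposition 8.1, $H$ is K-amenable, and the first assertion applies. ∎

These groups include all countable groups of interval exchange transformations. They also include all countable groups of orientation-preserving piecewise affine or piecewise projective homeomorphisms of an interval or the circle.

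## 9. Outlook

Lenhardt asks whether the transfers used in the Farrell–Jones conjecture for hyperbolic and CAT(0) groups have analogues in topological $K$-theory. Theorem A determines exactly how far an argument that proves $\gamma=1$ can go. Infinite groups with property (T) are not K-amenable [Cu], so for them such a transfer must use the reduced norm in an essential way. In particular, we do not settle surjectivity of the assembly map for $SL_3(\mathbb Z)$. We have also not treated locally compact groups or groupoids.

## Bibliography

[AK] Y. Arano, Y. Kubota, *A categorical perspective on the Atiyah–Segal completion theorem in KK-theory*, arXiv:1508.06815.

[BEL] U. Bunke, A. Engel, M. Land, *A stable ∞-category for equivariant KK-theory*, arXiv:2102.13372.

[BEW] A. Buss, S. Echterhoff, R. Willett, *Exotic crossed products and the Baum–Connes conjecture*, arXiv:1409.4332.

[BJ] S. Baaj, P. Julg, *Théorie bivariante de Kasparov et opérateurs non bornés dans les C\*-modules hilbertiens*, C. R. Acad. Sci. Paris 296 (1983).

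[BL] A. Bartels, W. Lück, *The Farrell–Hsiang method revisited*, Math. Ann. 354 (2012).

[Bl] B. Blackadar, *K-theory for operator algebras*, 2nd ed., Cambridge, 1998.

[BS] S. Baaj, G. Skandalis, *C\*-algèbres de Hopf et théorie de Kasparov équivariante*, K-Theory 2 (1989).

[Co] Y. Cornulier, *Commensurating actions for groups of piecewise continuous transformations*, arXiv:1803.08572.

[Cu] J. Cuntz, *K-theoretic amenability for discrete groups*, J. reine angew. Math. 344 (1983).

[De] C. Dell'Aiera, *Coarse geometry of Hecke pairs and the Baum–Connes conjecture*, arXiv:2112.10120.

[GHW] E. Guentner, N. Higson, S. Weinberger, *The Novikov conjecture for linear groups*, Publ. Math. IHÉS 101 (2005).

[HK] N. Higson, G. Kasparov, *E-theory and KK-theory for groups which act properly and isometrically on Hilbert space*, Invent. Math. 144 (2001).

[HLS] N. Higson, V. Lafforgue, G. Skandalis, *Counterexamples to the Baum–Connes conjecture*, Geom. Funct. Anal. 12 (2002).

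[HR] N. Higson, J. Roe, *Analytic K-homology*, Oxford, 2000.

[Ka] G. Kasparov, *Equivariant KK-theory and the Novikov conjecture*, Invent. Math. 91 (1988).

[Kr] J. Kranz, *An identification of the Baum–Connes and Davis–Lück assembly maps*, Münster J. Math. 14 (2021).

[La] V. Lafforgue, *La conjecture de Baum–Connes à coefficients pour les groupes hyperboliques*, J. Noncommut. Geom. 6 (2012).

[Le] F. Lenhardt, *The Baum-Connes conjecture, Swan group actions and controlled topology*, arXiv:1303.0701.

[Me] R. Meyer, *Homological algebra in bivariant K-theory and other triangulated categories II*, Tbilisi Math. J. 1 (2008).

[MN] R. Meyer, R. Nest, *The Baum–Connes conjecture via localisation of categories*, Topology 45 (2006).

[MNa] R. Meyer, G. Nadareishvili, *A universal coefficient theorem for actions of finite groups on C\*-algebras*, arXiv:2406.11787.

[OAI] OpenAI, *A torsion-free counterexample to reduced Baum–Connes injectivity* and *An irrational-trace counterexample to reduced Baum–Connes*, preprints, September 2026, github.com/openai/math.

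[Oy] H. Oyono-Oyono, *Baum–Connes conjecture and group actions on trees*, K-Theory 24 (2001).

[Pi] M. Pimsner, *KK-groups of crossed products by groups acting on trees*, Invent. Math. 86 (1986).

[RW] G. Raggio, R. Werner, *Quantum statistical mechanics of general mean field systems*, Helv. Phys. Acta 62 (1989).

[Sk] G. Skandalis, *Exact sequences for the Kasparov groups of graded algebras*, Canad. J. Math. 37 (1985).

[Tu] J.-L. Tu, *La conjecture de Baum–Connes pour les feuilletages moyennables*, K-Theory 17 (1999).

[Yu] G. Yu, *The coarse Baum–Connes conjecture for spaces which admit a uniform embedding into Hilbert space*, Invent. Math. 139 (2000).

## Abstract

A countable group satisfies the strong Baum–Connes conjecture if and only if it is K-amenable. We prove this relative to an arbitrary family of subgroups, by localizing high tensor powers of a Fredholm module. The results contain the Higson–Kasparov theorem for countable groups and Lenhardt's theorem on Farrell–Hsiang groups. They also characterize the existence of a dual Dirac morphism and establish the conjecture for countable groups of piecewise projective transformations.
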